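\documentclass[10pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\roman*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\mb}{\mathbf}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Stokes flow with an advancing contact point:\\ travelling waves at every speed and every contact angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
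\maketitle

\begin{abstract}
We consider 2D Stokes flow of a liquid that advances over a flat substrate, with surface tension, Navier slip and a fixed contact angle. We prove that travelling waves exist for every contact angle in $(0,\pi)$ and every positive capillary number $V$. Hence this model has no maximal speed of wetting. The free surface is a graph over the normal to the substrate, and its height grows like $|x|^\beta$ with $\tan(\pi\beta)=-2V$. For large $V$ the surface turns from the contact angle $\theta_b$ to the angle $\pi$ within a distance comparable to $\exp(-2\pi V/(1+\cos\theta_b))$ slip lengths. For small $V$ it obeys the Cox--Voinov relation uniformly over all distances. The existence proof uses no small parameter. A maximum principle fixes the sign of the shear stress on the substrate, a Riemann--Hilbert problem converts this sign into control of the geometry, and a fixed point argument then produces the waves.
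\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The problem}

In experiments a liquid can be spread steadily over a dry solid only up to a certain speed, beyond which air is entrained \cite{BR}. It is a basic question whether such a limit is already present in the hydrodynamics of the liquid alone. Eggers \cite{Eggers} argued, by matched asymptotics in the lubrication approximation, that an advancing contact line persists at all speeds when the gas is neglected. Computations for the full equations point the same way \cite{KSSE,KFPZ}. A proof for the Stokes equations has to deal with viscous stresses that are as large as the capillary ones, and with a free surface that is far from every equilibrium.

We answer the question in the simplest geometry, an unbounded liquid whose only length scale is the slip length. Slip is needed because of the paradox of Huh and Scriven \cite{HS}. Gnann, Kn\"upfer, Lam, Masmoudi and Sauer \cite{GKLMS} recently proved that this model is locally well posed for small angles and small compatible perturbations of a wedge at rest. We use their units, in which the viscosity, the surface tension and the slip length equal $1$. The speed $V>0$ of the contact point is then the capillary number.

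In the frame of the contact point the liquid occupies $\Omega=\{(x,y):y>0,\ x>X(y)\}$. It is bounded by the substrate $\partial_0\Omega=\{(x,0):x>0\}$ and by the free surface $\partial_1\Omega=\{(X(y),y):y>0\}$. An advancing travelling wave is a solution $(X,\mb u,p)$ of
\begin{equation}\label{system}
\begin{aligned}
\Delta\mb u-\nabla p=\mb 0,\qquad\nabla\cdot\mb u&=0&&\text{in }\Omega,\\
u_2=0,\qquad u_1-\partial_yu_1&=V&&\text{on }\partial_0\Omega,\\
\mb u\cdot\mb n=0,\qquad(2\cS(\mb u)-pI)\mb n&=-X''(1+X'^2)^{-3/2}\mb n&&\text{on }\partial_1\Omega,\\
X(0)=0,\qquad X'(0)&=\cot\theta_b.
\end{aligned}
\end{equation}
Here $\cS$ is the symmetric gradient, $\mb n$ is the outward normal and $\theta_b\in(0,\pi)$ is the contact angle. The profile $X(y)-Vt$, with the velocity $\mb u-V\mb e_1$, solves the evolution problem of \cite{GKLMS}, except that the slope at infinity is now an unknown.

\subsection{The main result}

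Let $\theta\in(0,\pi)$ be the inclination of the free surface, so that $X'=\cot\theta$, and let $r$ be the distance to the contact point. We put
\[
W:=1+\cos\theta_b,\qquad\theta_*:=\min\{\theta_b,\pi/2\},\qquad G(\theta):=\int_0^\theta\frac{s-\sin s\cos s}{2\sin s}\dd s .
\]
The number $W$ is the work of adhesion. The function $G$ of Voinov and Cox \cite{Voinov,Cox} is an increasing bijection of $(0,\pi)$ onto $(0,\infty)$.

\begin{theorem}[Main theorem]\label{main}
Let $\theta_b\in(0,\pi)$. For every $V>0$ the system \eqref{system} has a solution, and these solutions have the following properties.
\begin{enumerate}
\item (Regularity) The profile $X\in C^1([0,\infty))$ is analytic on $(0,\infty)$, where $\theta_*<\theta<\pi$. The velocity and the pressure are smooth on $\overline\Omega\setminus\{\mb 0\}$. The velocity is continuous on $\overline\Omega$, vanishes at the contact point and tends to $V\mb e_1$ at infinity.
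\item (Drag and dissipation) We have $|\mb u|<V$ on $\partial\Omega$, and
\[
\int_{\partial_0\Omega}(V-u_1)\dd x=W,\qquad 2\int_\Omega|\cS(\mb u)|^2+\int_{\partial_0\Omega}(V-u_1)^2\dd x=VW .
\]
\item (Far field) As $y\to\infty$ we have $X(y)\to-\infty$, and $y/|X(y)|^\beta$ has a finite positive limit, where $\beta=1-\pi^{-1}\arctan(2V)$.
\item (Fast waves) Let $V\geq1$ and $\ell:=\exp(-2\pi V/W)$. There are $C,\kappa>0$, depending only on $\theta_b$, such that
\[
\pi-\theta\leq C(\ell/r)^\kappa\qquad\text{on }\partial_1\Omega .
\]
For every $\delta>0$ there is $\lambda>0$, depending only on $\theta_b$ and $\delta$, such that $|\theta-\theta_b|\leq\delta$ where $r\leq\lambda\ell$.
\item (Slow waves) As $V\to0$,
\[
\sup_{\partial_1\Omega}\big|\theta-G^{-1}\big(G(\theta_b)+V\ln(1+r)\big)\big|\to0 .
\]
\end{enumerate}
\end{theorem}

Existence and parts (i)--(iii) are proved in Section \ref{existence}, and parts (iv) and (v) in Section \ref{asymptotics}.

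\subsection{Comments and related work}

Parts (ii) and (iv) explain how the liquid copes with high speeds. The drag of the substrate equals $W$ whatever the speed. As $V$ grows, the capillary force that balances this drag is applied within an ever smaller tip. A force $W$ applied at the scale $\ell$ creates the velocity difference $(2\pi)^{-1}W\ln(1/\ell)$ between the tip and the slip scale, and this difference must be $V$. Part (iv) determines the size of the tip up to a constant factor. Since the theorem covers every pair $(\theta_b,V)$, it also applies when the microscopic angle is a prescribed function of the speed with values in $(0,\pi)$.

The exponential smallness of such tips was discovered by Jeong and Moffatt \cite{JM} in an exact solution without a substrate. Kamal, Sprittles, Snoeijer and Eggers \cite{KSSE} found by asymptotics and computation that it persists at a contact line, with the slip length as prefactor. The exponent in (iii) is a root of the equation obtained in the local analysis of rolling contact lines by Benney and Timson \cite{BT}, as corrected in \cite{ND}. Part (v) is the relation of \cite{Voinov,Cox}. These laws are thus not new as predictions. Our contribution is the existence of solutions at all speeds, and the proof that they obey these laws.

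Steady flows with moving contact points have been constructed with slip by Kr\"oner \cite{Kroner} and Socolowsky \cite{Socolowsky}. Without slip they have been studied at the angle $\pi$ by Pukhnachov and Solonnikov \cite{PS} and by Friedman and Vel\'azquez \cite{FV}. The evolution near an equilibrium is treated in \cite{GT,GKLMS}. All these constructions are perturbative or local. For the thin-film equation, where travelling waves solve an ordinary differential equation, the Cox--Voinov relation was proved in \cite{GGO,GW}. To our knowledge Theorem \ref{main} is the first existence result for a steadily moving contact line in Stokes flow that restricts neither the speed nor the angle.

We prove neither uniqueness nor stability, and (i)--(v) are statements about the waves that we construct. Gravity, inertia and the stresses of the gas are absent from the model.

\subsection{Method and structure of the paper}

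We describe the flow by two holomorphic functions on a half-plane. This description of steady free surfaces goes back to Garabedian \cite{Garabedian} and Richardson \cite{Richardson}, and it is used in \cite{JM}. The slip condition prevents an explicit solution, and two sign properties take its place.

The first concerns Miranda's function $|\nabla\psi|^2-\psi\Delta\psi$ of the stream function $\psi$, which is subharmonic \cite{Miranda}. Its normal derivative vanishes on a steady free surface. As a result the liquid on the substrate never overtakes the substrate, whatever the geometry, and the accumulated drag is a monotone function. The second is the identity \eqref{sign} below, which turns this monotonicity into a bound on an argument function. That bound keeps the free surface in a compact family of graphs.

Section \ref{setup} introduces this family and proves \eqref{sign}. Section \ref{apriori} contains the maximum principle and the a priori estimates for a problem in which the friction acts only on a bounded interval. Section \ref{existence} solves that problem by the Schauder--Tychonoff theorem and removes the truncation. Section \ref{asymptotics} treats large and small speeds.

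\section{The problem and its reformulation}\label{setup}

\begin{definition}[Notation]\leavevmode
\begin{itemize}
\item We put $a:=\theta_*/\pi$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$, and constants called $C$, depend only on $\theta_b$.
\item $\HH$ is the upper half-plane, $\HH^*:=\overline\HH\setminus\{0\}$, and $\zeta=e^{\xi+i\eta}\in\HH^*$. The points $\zeta=\sigma>0$ will correspond to the substrate, and the points $\zeta=-\tau<0$ to the free surface.
\item We fix a smooth function $\mu\geq0$ supported in $[1/2,1]$ with $\int\mu(\sigma)\dd\sigma/\sigma=1$. The average of $f$ at the scale $\rho$ is $\av f_\rho:=\int\mu(\sigma/\rho)f(\sigma)\dd\sigma/\sigma$.
\end{itemize}
\end{definition}

By \emph{local regularity} we mean the Plemelj--Privalov estimates \cite{Musk}. If the density of a Cauchy integral, or the real part of a bounded holomorphic function, is $C^{n,1/2}$ on a boundary interval, then the function is $C^{n,1/2}$ up to every smaller interval, with the corresponding bound. We always apply this after rescaling to $|\zeta|\asymp1$.

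\subsection{Conformal description of the domain}

We generate the domain from the height of its free surface, and we write the height in the classical exponential form of a Pick function.

\begin{definition}[Shapes]
For a measurable $\alpha:(0,\infty)\to[\theta_*,\pi]$ and $m\geq0$, put
\begin{gather}
Y(\zeta):=m\exp\Big(\frac1\pi\int_0^\infty\alpha(\sigma)\Big(\frac1{\sigma+1}-\frac1{\sigma-\zeta}\Big)\dd\sigma\Big),\qquad h(\tau):=Y(-\tau),\label{Y}\\
c:=1-\frac1\pi\int_0^\infty\frac{h(\tau)\dd\tau}{\tau(\tau+1)},\qquad z(\zeta):=c\zeta+\frac\zeta\pi\int_0^\infty\frac{h(\tau)\dd\tau}{\tau(\tau+\zeta)},\qquad d(\rho):=\frac{h(\rho)}{z(\rho)}.\label{z}
\end{gather}
We call $(\alpha,m)$ a shape if $c\geq0$. Shapes converge if $\alpha$ converges weakly-$*$ in $L^\infty$ and $m$ converges.
\end{definition}

Thus $z(1)=1$ and $d(1)=m$. For $m=0$ we have $z(\zeta)=\zeta$.

\begin{lemma}[Properties of shapes]\label{shapes}\leavevmode
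\begin{enumerate}
\item For $\rho>0$ we have $ah\leq\rho h'\leq h$, $az\leq\rho z'\leq z$ and $1-\rho z'/z\asymp d\lesssim1$. The derivative $z'(\rho)$ decreases to $c$.
\item The set of shapes is compact, and $z\in C^\infty_{\rm loc}(\HH^*)$ depends continuously on the shape. The rescaled map $z(\rho\zeta)/z(\rho)$ belongs to the shape $(\alpha(\rho\,\cdot),d(\rho))$. On $\HH^*$ we have $|z(\zeta)|\asymp|\zeta z'(\zeta)|\asymp z(|\zeta|)$.
\item We have $\Im z(-\tau)=h(\tau)$. The angle $\theta(\tau):=\arg(-z'(-\tau))\in(0,\pi]$ satisfies $\pi-\theta\asymp\sin\theta\asymp d(\tau)$. If $m>0$, then $z$ maps $\HH$ conformally onto a domain $\Omega=\{y>0,\ x>X(y)\}$ with $X(0)=0$. Its free surface is analytic and has the inclination $\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{Y} and \eqref{z},
\begin{equation}\label{logder}
\frac{\rho h'(\rho)}{h(\rho)}=\frac1\pi\int_0^\infty\frac{\rho\,\alpha(\sigma)}{(\sigma+\rho)^2}\dd\sigma,\qquad z(\rho)-c\rho=\frac1\pi\int_0^\infty\frac{h(\rho s)}{s(s+1)}\dd s .
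\end{equation}
So the derivatives of $\ln h$ and of $\ln(z-c\rho)$ with respect to $\ln\rho$ lie between $\inf\alpha/\pi$ and $\sup\alpha/\pi$. Moreover
\[
z(\rho)-\rho z'(\rho)=\frac1\pi\int_0^\infty\frac{h(\rho s)\dd s}{s(s+1)^2}\asymp h(\rho),\qquad z'(\zeta)=c+\frac1\pi\int_0^\infty\frac{h'(\tau)}{\tau+\zeta}\dd\tau .
\]
The statement on rescaling is a change of variables. Since $h(\tau)\geq m\tau$ on $(0,1)$, every shape has $m\leq2\pi$, and hence $d\leq2\pi$. This proves (i).

The condition $c\geq0$ is closed by Fatou's lemma, so the set of shapes is compact. We have
\begin{equation}\label{subtracted}
z(\zeta)=\zeta+\frac{\zeta(1-\zeta)}\pi\int_0^\infty\frac{Y(-\tau)\dd\tau}{\tau(\tau+1)(\tau+\zeta)} .
\end{equation}
For $\Re\tau\geq0$ we have $|Y(-\tau)|\lesssim m\max\{|\tau|^a,|\tau|\}$, so the path may be turned to the positive imaginary axis. Hence $z$ is holomorphic near $\HH^*$, and it depends continuously on the shape by dominated convergence.

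Plemelj's formula gives $\Im z(-\tau)=h(\tau)$. If $m>0$, then $\Im z>0>\Im z'$ on $\HH^*\setminus(0,\infty)$, while $z,z'>0$ on $(0,\infty)$. So for no shape do $z$ or $z'$ vanish on $\HH^*$. Compactness and rescaling now give the rest of (ii).

Next, $\sin\theta=h'(\tau)/|z'(-\tau)|\asymp d(\tau)$. By \eqref{subtracted} we have $z'(-1)=1+O(m)$, so $\pi-\theta\lesssim d$ by rescaling. For $m>0$ the height $h$ increases strictly from $0$ to $\infty$. Thus $z$ is continuous on $\overline\HH$, tends to infinity at infinity, and maps $\R$ injectively onto $\partial\Omega$. The argument principle, applied to $1/(z+i)$, completes the proof.
\end{proof}

From now on we identify $z=x+iy$, regard functions of $\zeta$ as functions on $\Omega$, and write $f_z:=f'/z'$.

\subsection{Two Riemann--Hilbert problems}

\begin{lemma}[The function $k$]\label{k}
Given a shape, let
\[
k:=\zeta z'B,\qquad B(\zeta):=\frac{\sqrt\zeta}\pi\int_0^\infty\frac{h(\tau)}{\tau|z'(-\tau)|}\,\frac{\dd\tau}{\sqrt\tau(\tau+\zeta)} .
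\]
Then $k$ is real on $(0,\infty)$, and $\Re(ke^{-i\theta})=h$ at $\zeta=-\tau$. The function $k\in C^\infty_{\rm loc}(\HH^*)$ depends continuously on the shape, and $|B|+|k_z|\lesssim d(|\zeta|)^{1/2}\lesssim1$.
\end{lemma}
\begin{proof}
At $\zeta=-\tau$ we have $\zeta z'=\tau|z'|e^{i\theta}$, so the boundary values follow from Plemelj's formula. By Lemma \ref{shapes}, the density $h/(\tau|z'|)$ and each of its derivatives in $\ln\tau$ are bounded by a multiple of $d(\tau)$. Moreover $d(\rho e^s)\lesssim\min\{1,d(\rho)e^{|s|}\}$. Local regularity therefore gives, for $|\zeta|=\rho$,
\[
|B|+|\zeta B'|\lesssim\int_\R\min\{1,d(\rho)e^{|s|}\}e^{-|s|/2}\dd s\lesssim d(\rho)^{1/2}.
\]
Finally $k_z=(1+\zeta z''/z')B+\zeta B'$. The continuity follows by dominated convergence.
\end{proof}

The second problem asks for a holomorphic function $P$, continuous on $\HH^*$, with
\begin{equation}\label{RH}
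\Re P(\sigma)=R(\sigma),\qquad\Re\big(P(-\tau)e^{-i\theta(\tau)}\big)=1 .
\end{equation}
We shall see that $\cos\theta_b-R(\sigma)$ is the drag on the substrate between $0$ and $z(\sigma)$. We always write $P=R+iA$ on $(0,\infty)$. We consider shapes with
\begin{equation}\label{N}
\int_0^1\frac{\dd\sigma}{z(\sigma)}<\infty ,
\end{equation}
a condition which implies $m>0$.

\begin{lemma}[The function $P$]\label{P}
Let a shape satisfy \eqref{N}, and let $R:(0,\infty)\to[-1,\cos\theta_b]$ be nonincreasing and locally Lipschitz. Define
\begin{gather*}
g(\sigma):=\frac{1+R(\sigma)}{\sigma z'(\sigma)},\qquad g(-\tau):=\frac{1+\cos\theta(\tau)}{\tau|z'(-\tau)|},\qquad I(\rho):=\frac1\pi\int_{-\rho}^\rho g\dd t,\\
P(\zeta):=-1+\frac{\zeta z'(\zeta)}{\pi i}\int_\R\frac{g(t)}{t-\zeta}\dd t .
\end{gather*}
\begin{enumerate}
\item $P$ solves \eqref{RH}, and every bounded solution of \eqref{RH} equals $P$.
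\item On $(0,\infty)$ we have
\begin{equation}\label{Alower}
A\geq\sqrt{1-R^2},\qquad A(\sigma)\geq\frac{z'(\sigma)}\pi\int_0^\sigma\frac{R(t)-R(\sigma)}{z(t)}\dd t .
\end{equation}
In particular $|P|\geq1$ and $\theta_*\leq\arg P\leq\pi-\arctan A$ there.
\item For $\rho>0$ and $|\zeta|=\rho$,
\begin{gather}
\av{A/z'}_\rho\lesssim\int_\R\frac{\rho\,g(t)}{\rho+|t|}\dd t,\qquad\av{A/z'}_\rho=I(\rho)+O\big(\rho/z(\rho)\big),\label{average}\\
|P(\zeta)|\lesssim1+z'(\rho)I(\rho)+\sup_{\rho/4<\sigma<4\rho}|\sigma R'(\sigma)| .\label{Pbound}
\end{gather}
\item If $\alpha=\arg P$ on $(0,\infty)$, then
\begin{equation}\label{ode}
\rho d'(\rho)/d(\rho)\leq Cd(\rho)-C^{-1}\av{\arctan A}_\rho .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{shapes},
\begin{equation}\label{g}
0\leq g(t)\lesssim1/z(|t|),\qquad g(-\tau)\lesssim d(\tau)^2/z(\tau).
\end{equation}
So the integrals converge, by \eqref{N} and since $z(\rho)\geq\rho^a$ for $\rho\geq1$.

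(i) Plemelj's formula gives \eqref{RH}. Let $F$ be bounded, holomorphic and continuous on $\HH^*$. The function $\rho/z(\rho)$ is monotone, so it tends to $0$ as $\rho\to0$ by \eqref{N}. Hence Cauchy's formula over $\R$ applies to $F/(\zeta z')$. We use it at $\zeta$ and at $\bar\zeta$, and obtain
\begin{equation}\label{schwarz}
F(\zeta)=\frac{\zeta z'(\zeta)}{\pi i}\int_\R\Re\Big(\frac{F(t)}{tz'(t)}\Big)\frac{\dd t}{t-\zeta}.
\end{equation}
Taking for $F-1$ a bounded solution of \eqref{RH} proves (i).

(ii) Fix $\sigma$, and let $\gamma:=\arccos R(\sigma)$. We subtract \eqref{schwarz} for the constant $F=1+e^{i\gamma}$ from the formula for $P+1$. The imaginary part at $\zeta=\sigma$ is
\begin{equation}\label{sign}
A(\sigma)-\sin\gamma=\frac{\sigma z'(\sigma)}\pi\bigg(\int_0^\infty\frac{R(t)-R(\sigma)}{\sigma-t}\,\frac{\dd t}{tz'(t)}+\int_0^\infty\frac{1-\cos(\theta(\tau)-\gamma)}{\sigma+\tau}\,\frac{\dd\tau}{\tau|z'(-\tau)|}\bigg).
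\end{equation}
Both integrands are nonnegative. This gives \eqref{Alower}, since $tz'\leq z$. The bounds on $\arg P$ follow from $|P|\geq1$ and $-1\leq R\leq\cos\theta_b$.

(iii) We have
\begin{equation}\label{Aformula}
\frac{A(\sigma)}{z'(\sigma)}=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{\sigma g(t)}{\sigma-t}\dd t .
\end{equation}
Hence $\av{A/z'}_\rho=\pi^{-1}\int K(t/\rho)g(t)\dd t$ with $K(t):=\mathrm{p.v.}\int\mu(s)(s-t)^{-1}\dd s$. The kernel $K$ is smooth, with $K(0)=1$ and $|K(t)|\lesssim(1+|t|)^{-1}$. Now \eqref{average} follows from \eqref{g} and
\[
\int_0^\infty\min\Big\{\frac t\rho,\frac\rho t\Big\}\frac{\dd t}{z(t)}\lesssim\frac\rho{z(\rho)},
\]
which is a consequence of Lemma \ref{shapes}(i). For \eqref{Pbound} we use local regularity on $|t|\asymp\rho$ and the same bounds elsewhere.

(iv) By \eqref{logder},
\[
\frac{\rho d'}d=1-\frac{\rho z'}z-\frac1\pi\int_0^\infty\frac{\rho(\pi-\alpha)}{(\sigma+\rho)^2}\dd\sigma ,
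\]
and $\pi-\alpha\geq\arctan A\geq0$ by (ii).
\end{proof}

\subsection{Steady flows}

\begin{definition}[Steady pairs]
A steady pair consists of a shape and a bounded holomorphic function $P\in C^{1,1/2}_{\rm loc}(\HH^*)$ such that $\Re(Pe^{-i\theta})=1$ and $k=hP$ on the negative axis. If $m>0$, we define on $\Omega$
\[
\psi:=\tfrac12(y\Im P-\Im k),\qquad\mb u:=(\partial_y\psi,-\partial_x\psi),\qquad p:=-\Im P_z,\qquad\cM:=|\nabla\psi|^2-\psi\Delta\psi .
\]
\end{definition}

The rescaling of Lemma \ref{shapes}(ii), with $P$ replaced by $P(\rho\,\cdot)$, preserves steady pairs and the values of $\mb u$.

\begin{lemma}[Steady pairs solve the free-boundary problem]\label{flow}
For a steady pair with $m>0$, the functions $(\mb u,p)$ satisfy the first and the third line of \eqref{system}, and $\psi=0$ on $\partial\Omega$. With $q$ the tangential velocity on the free surface,
\begin{equation}\label{traces}
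P=(1+2iq)e^{i\theta}\quad\text{on }\partial_1\Omega,\qquad\quad u_2=0,\quad2u_1=A-k_z,\quad\partial_yu_1=R'/z'\quad\text{on }\partial_0\Omega .
\end{equation}
The functions $\mb u$ and $\cM$ are bounded, and they are $C^1$ on $\overline\Omega\setminus\{\mb 0\}$.
\end{lemma}
\begin{proof}
Differentiation gives
\begin{equation}\label{u}
2(u_1-iu_2)=\Im P+yP_z-k_z,\qquad\Delta\psi=\Re P_z .
\end{equation}
The Cauchy--Riemann equations for $P_z$ are then the Stokes equations. The function $\psi$ vanishes on $\partial_0\Omega$ because $k$ is real there, and on $\partial_1\Omega$ because $k=yP$. With \eqref{u} this gives \eqref{traces} on $\partial_0\Omega$.

On $\partial_1\Omega$ let $s$ be the arc length, $\mb t=e^{i\theta}$ and $\mb n=ie^{i\theta}$, and define the real function $q$ by $P=(1+2iq)e^{i\theta}$. Differentiating $k=yP$ in $s$ gives $yP_z-k_z=-(1+2iq)\sin\theta$. So $\mb u=q\mb t$ by \eqref{u}. Since $P_z=e^{-i\theta}\partial_sP$, we also have
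\[
\Delta\psi=-2q\,\partial_s\theta,\qquad p=-2\partial_sq-\partial_s\theta .
\]
The vorticity is $-\Delta\psi$, and therefore
\[
2\,\mb t\cdot\cS(\mb u)\mb n=2\,\mb n\cdot\partial_s\mb u+\Delta\psi=0,\qquad\mb n\cdot\cS(\mb u)\mb n=-\mb t\cdot\partial_s\mb u=-\partial_sq .
\]
Hence $(2\cS(\mb u)-pI)\mb n=(\partial_s\theta)\mb n$, and $\partial_s\theta=-X''(1+X'^2)^{-3/2}$.

By local regularity for $P/(\zeta z')$, the function $P$ is smooth up to the negative axis. Together with Cauchy's estimate this gives $|\zeta P'|\lesssim(1+\sup|P|)/\eta$. Since $y\lesssim\eta z(|\zeta|)$, the velocity is bounded by \eqref{u} and Lemma \ref{k}. Then $|\psi|\lesssim\eta z(|\zeta|)\sup|\mb u|$, so $\cM$ is bounded too. Near a point of $\partial_0\Omega$ we have $|P_{zz}|\leq\mathrm{const}\cdot y^{-1/2}$. So $yP_{zz}$ and $\psi\nabla\Delta\psi$ extend continuously by $0$, which proves the last claim.
\end{proof}

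It remains to find a steady pair that has the right contact angle and satisfies the slip condition $R'=-(V-u_1)z'$.

\section{A priori estimates}\label{apriori}

We fix a smooth cut-off $\vartheta$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\begin{definition}[Truncated waves]
Let $L\geq1$ and $V\in\R$. A truncated wave is a steady pair that satisfies \eqref{N}, $\alpha=\arg P$ on $(0,\infty)$, and
\begin{equation}\label{truncated}
R'(\sigma)=-\vartheta(\sigma/L)(V-u_1)_+z'(\sigma),\qquad R(0+)=\cos\theta_b,\qquad R(2L)=-1 .
\end{equation}
\end{definition}

The positive part makes $R$ monotone, so that Lemma \ref{P} applies to truncated waves. We show first that it can be dropped.

\subsection{The maximum principle}

For a steady pair with $m>0$ the stream function is biharmonic. So
\[
\Delta\cM=2|\nabla^2\psi|^2-(\Delta\psi)^2=2|\cS(\mb u)|^2 ,
\]
which is Miranda's identity \cite{Miranda}. On $\partial\Omega$ we have $\psi=0$. With $\mb t$ a unit tangent, this gives
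\[
\cM=|\mb u|^2,\qquad\partial_{\mb n}\cM=\partial_{\mb n}\psi\,\big(\nabla^2\psi(\mb n,\mb n)-\nabla^2\psi(\mb t,\mb t)\big)=2\,\mb u\cdot\cS(\mb u)\mb n .
\]
By Lemma \ref{flow} we therefore have
\begin{equation}\label{neumann}
\partial_{\mb n}\cM=0\quad\text{on }\partial_1\Omega,\qquad\quad\partial_{\mb n}\cM=-u_1R'/z'\quad\text{on }\partial_0\Omega .
\end{equation}
For a compactly supported $C^2$ function $\chi$ of $\xi=\ln|\zeta|$, Green's formula now gives the local energy identity
\begin{equation}\label{energy}
2\int_\Omega\chi|\cS(\mb u)|^2=\int_\R\int_0^\pi\cM\chi''\dd\eta\dd\xi-\int_0^\infty\chi u_1R'\dd\sigma .
\end{equation}
We shall use the cut-offs $\chi_n(\xi):=\vartheta(|\xi|/n)$, for which $\int(|\chi_n'|^2+|\chi_n''|)\dd\xi\to0$.

\begin{proposition}[The substrate is faster than the liquid on the boundary]\label{max}
Every truncated wave has $V>0$ and $\cM\leq V^2$. In particular $|\mb u|\leq V$ on $\partial\Omega$. Moreover $|P|\leq2V+C$ and $2\int_\Omega|\cS(\mb u)|^2\leq VW$.
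\end{proposition}
\begin{proof}
Let $N:=(\cM-V_+^2)_+$. At a point of $\partial_0\Omega$ with $N>0$, either $u_1>V$ and $R'=0$, or $u_1<0$ and $R'\leq0$. So $N\partial_{\mb n}\cM\leq0$ on $\partial\Omega$ by \eqref{neumann}. Testing $\Delta\cM\geq0$ with $\chi_n^2N$ in the variables $(\xi,\eta)$ gives
\[
\iint\chi_n^2|\nabla N|^2\leq4\iint N^2|\chi_n'|^2\to0 ,
\]
since $N$ is bounded. Thus $N$ is constant. If it were positive, then $\cS(\mb u)=0$ and so $R'=0$, contrary to \eqref{truncated}. Hence $\cM\leq V_+^2$. If $V\leq0$, then $u_1=0$ on $\partial_0\Omega$, and again $R'=0$. So $V>0$.

The bound on $P$ holds on the boundary by \eqref{traces} and Lemma \ref{k}. It holds inside because $P$ is bounded. The last claim is \eqref{energy} with $\chi=\chi_n$.
\end{proof}

\subsection{The cost of an open angle}

Let $\Omega_\rho$ be the image under $z$ of $\{\zeta\in\HH:\rho/2<|\zeta|<\rho\}$. The next lemma is a quantitative form of the paradox of Huh and Scriven: each scale at which the liquid moves and $\theta$ is not close to $\pi$ dissipates a definite amount of energy.

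\begin{lemma}[Korn's inequality at one scale]\label{korn}
For every shape, every $\rho>0$ and every $\mb v\in H^1(\Omega_\rho)$ tangent to $z(\R)\cap\partial\Omega_\rho$,
\[
d(\rho)^2\av{v_1^2}_\rho+\int_{\Omega_\rho}|\nabla\mb v|^2\lesssim\int_{\Omega_\rho}|\cS(\mb v)|^2 .
\]
\end{lemma}
\begin{proof}
By rescaling we may take $\rho=1$. A rigid motion with $v_2=0$ on a horizontal segment is constant. So, for a fixed shape, Korn's inequality on the Lipschitz domain $\Omega_1$ bounds $\|\nabla\mb v\|_{L^2}$ by a multiple of $\|\cS(\mb v)\|_{L^2}$, for all $\mb v$ with $v_2=0$ on the bottom.

We pull the Cartesian components back to the half-annulus. This class of fields and the norm $\|\nabla\mb v\|_{L^2}$ are then independent of the shape, while the coefficients of $\cS$ depend continuously on it. So the constant is locally uniform in the shape, and uniform by compactness.

By the Poincar\'e and trace inequalities, the traces of $\mb v$ differ in $L^2$ from a constant $\bar{\mb v}$ by $O(\|\nabla\mb v\|_{L^2})$. Tangency on the bottom gives $|\bar v_2|\lesssim\|\nabla\mb v\|_{L^2}$. On the free side $v_1\sin\theta=v_2\cos\theta$ and $\sin\theta\asymp d(1)$, so that $d(1)|\bar v_1|\lesssim\|\nabla\mb v\|_{L^2}$. This bounds the first term.
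\end{proof}

\subsection{Bounds independent of the truncation}

\begin{proposition}[The speed controls the shape]\label{bounds}
Let $V_0>0$. There are $L_0,C_0\geq1$, $\kappa>0$ and $0<c_1<c_2<1$, depending only on $\theta_b$ and $V_0$, such that every truncated wave with $L\geq L_0$ has the following properties.
\begin{enumerate}
\item If $V\geq V_0$, then $d(\rho)\leq C_0\rho^{-\kappa}$ for $\rho\geq1$, and $c>c_1$.
\item If $V\leq V_0$, then $\int_0^1\dd\sigma/z\leq C_0$ and $c<c_2$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (i), Steps 1 and 2 show that $d$ decays once it is small, and Step 3 shows that it becomes small. Step 4 proves (ii).

\emph{Step 1: the scales with friction.} By \eqref{truncated} and Proposition \ref{max},
\begin{equation}\label{friction}
0\leq\av{V-u_1}_\rho\lesssim1/z(\rho)\qquad\text{for }\rho\leq L .
\end{equation}
By Chebyshev's inequality there is therefore $\rho_0=\rho_0(\theta_b,V_0)\geq1$ such that
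\begin{equation}\label{half}
\av{\mb 1_{\{u_1\geq V/2\}}}_\rho\geq1/2\qquad\text{for }\rho_0\leq\rho\leq L .
\end{equation}
Where $u_1\geq V/2$ we have $A=2u_1+k_z\geq V_0-Cd^{1/2}$, and $A\geq0$ everywhere. We choose $\epsilon_0$ so small that $d(\rho)\leq\epsilon_0$ implies $A\geq V_0/2$ on $\{u_1\geq V/2\}\cap[\rho/2,\rho]$. After decreasing $\epsilon_0$, we obtain from \eqref{ode} a $\kappa>0$ such that
\begin{equation}\label{trap}
d(\rho)\leq\epsilon_0\quad\Longrightarrow\quad\rho d'(\rho)\leq-\kappa d(\rho)
\end{equation}
for $\rho_0\leq\rho\leq L$.

\emph{Step 2: the scales without friction.} Suppose that $L\geq\rho_0$ and $d(L)\leq\epsilon_1\leq\epsilon_0$. The function $g$ vanishes on $[2L,\infty)$. So \eqref{Aformula}, \eqref{average} and Step 1 give, for $\sigma>2L$,
\[
\frac{A(\sigma)}{z'(\sigma)}\geq\frac1\pi\int_\R\frac{Lg(t)}{L+|t|}\dd t\gtrsim\av{A/z'}_L\gtrsim\frac{V_0}{z'(L)} .
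\]
If $\rho\geq4L$ and $z(\rho)/\rho\geq z(L)/(2L)$, it follows that $A\gtrsim V_0$ on $(\rho/2,\rho)$. After decreasing $\epsilon_0$ and $\kappa$, we thus have \eqref{trap} at such $\rho$ too.

On $[L,4L]$ we have $d\leq4d(L)$, and we take $\epsilon_1\leq\epsilon_0/4$. As long as the condition on $z(\rho)/\rho$ holds, $d$ then decays, and Lemma \ref{shapes}(i) gives
\[
\ln\frac{z(L)/L}{z(\rho)/\rho}\lesssim\int_L^\rho d(\sigma)\frac{\dd\sigma}\sigma\lesssim\epsilon_1(1+\kappa^{-1}).
\]
We fix $\epsilon_1$ so small that the left side is at most $\frac12\ln2$. By continuity the condition never fails. Hence $d(\rho)\leq4d(L)(4L/\rho)^\kappa$ for all $\rho\geq L$.

\emph{Step 3: the entry scale.} By \eqref{half}, Lemma \ref{korn} and Proposition \ref{max},
\[
V^2\sum_{\rho_0\leq2^j\leq L}d(2^j)^2\lesssim\int_\Omega|\cS(\mb u)|^2\leq V .
\]
So there is $L_0=L_0(\theta_b,V_0)$ such that, for $L\geq L_0$, we have $d\leq\epsilon_1$ at some point of $[\rho_0,L_0]$. Steps 1 and 2 now give $d(\rho)\leq C_0\rho^{-\kappa}$ for $\rho\geq1$. Since $c=\lim z(\rho)/\rho$, we get $\ln(1/c)\lesssim\int_1^\infty d\dd\rho/\rho\leq C_0/\kappa$. This proves (i).

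\emph{Step 4: small speeds.} If $V\leq V_0$, then $A\leq2V_0+C$, so $I(1)\lesssim V_0+1$ by \eqref{average}. Also $|R'|\leq2V_0z'$ and $\sigma\leq z(\sigma)\leq\sigma^a$ on $(0,1)$. So $1+R\geq W/2$ on an interval $(0,t_1)$ with $t_1=t_1(\theta_b,V_0)<1$, and
\[
\int_0^1\frac{\dd\sigma}z\lesssim I(1)+\ln\frac1{t_1}.
\]
By \eqref{logder} we have $z(\sigma)\leq\sigma+(1-c)\sigma^a$ on $(0,1)$. So the bound on the integral keeps $c$ away from $1$.
\end{proof}

\section{Existence for the full nonlinear system}\label{existence}

\subsection{Construction of truncated waves}

In the fixed point problem the speed is an output. We steer it to the prescribed value through the parameter $c$.

\begin{proposition}[Existence of truncated waves]\label{fixed}
Let $V_0>0$ and $L\geq L_0$. There is a truncated wave with $V=V_0$. It satisfies
\begin{equation}\label{slope}
\frac{\mathrm d}{\mathrm d\tau}\big(\Re z(-\tau)-h(\tau)\cot\theta_*\big)\leq-c_1\qquad\text{for }\tau>0 .
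\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: the map.} Let $\epsilon\in(0,\pi/2)$ and $\Lambda\geq2$ be parameters. Let $\mathcal K$ be the set of triples $(\alpha,R,c)$ with $\theta_*\leq\alpha\leq\pi-\epsilon$ and $c\in[c_1,c_2]$, in which $R$ is absolutely continuous with
\[
R(0)=\cos\theta_b,\qquad R=-1\text{ on }[2L,\infty),\qquad-\Lambda\max\{\sigma^{a-1},1\}\leq R'\leq0 .
\]
With the weak-$*$ topology for $\alpha$ and the uniform topology for $R$, this set is nonempty, convex, compact and metrisable.

For a triple in $\mathcal K$, the bound $\alpha\leq\pi-\epsilon$ makes the integral defining $c$ in \eqref{z} converge. So the given $c$ determines $m>0$, and hence a shape, which depends continuously on $(\alpha,c)$. By \eqref{logder},
\begin{equation}\label{nondeg}
z(\sigma)\geq(1-c_2)z(\rho)(\sigma/\rho)^{1-\epsilon/\pi}\quad(\sigma\leq\rho\leq1),\qquad\quad d(\rho)\lesssim c_1^{-1}\rho^{-\epsilon/\pi}\quad(\rho\geq1).
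\end{equation}
In particular \eqref{N} holds. Let $k$ and $P$ be given by Lemmas \ref{k} and \ref{P}, and put $u_1:=(A-k_z)/2$ on $(0,\infty)$. Since $A\geq0$, we have $u_1\geq-C_1$ with a constant $C_1=C_1(\theta_b)\geq1$. So there is exactly one $V\in\R$ with
\[
\int_0^\infty\vartheta(\sigma/L)(V-u_1)_+z'\dd\sigma=W .
\]
We define the new triple by
\begin{gather*}
\tilde\alpha:=\min\{\arg P,\pi-\epsilon\},\qquad\tilde R(\sigma):=\cos\theta_b-\int_0^\sigma\vartheta(t/L)(V-u_1)_+z'\dd t,\\
\tilde c:=\min\{c_2,\max\{c_1,c+V_0-V\}\}.
\end{gather*}

We divide $V\leq u_1+(V-u_1)_+$ by $z'$ and average at the scale $1$. By \eqref{average} and \eqref{g},
\begin{equation}\label{Vbound}
\bar V:=V_++C_1\lesssim1+\int_0^1\frac{\dd\sigma}z .
\end{equation}
By \eqref{nondeg} the right side is bounded in terms of $\epsilon$ and $c_2$. Moreover $|\tilde R'|\leq\bar Vz'\leq\bar V\max\{\sigma^{a-1},1\}$, and $\tilde\alpha\geq\theta_*$ by Lemma \ref{P}(ii). So, given $\epsilon$, we can fix $\Lambda$ such that $\mathcal K$ is mapped into itself.

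The map is continuous. Along a convergent sequence of triples, $g$ converges locally uniformly on $\R\setminus\{0\}$ with uniform local Lipschitz bounds. By \eqref{g} and \eqref{nondeg}, $g(t)/(1+|t|)$ has a fixed integrable majorant. Hence $P$ and $u_1$ converge locally uniformly on $(0,\infty)$, and so does $\arg P$, because $|P|\geq1$. Dominated convergence then gives the convergence of $V$ and $\tilde R$. By the Schauder--Tychonoff theorem there is a fixed point, which we consider from now on.

\emph{Step 2: the cut-off in $\tilde\alpha$ is inactive.} Let $t_1:=(W/(2\bar V))^{1/a}\leq1$. Then $1+R\geq W/2$ on $(0,t_1]$. Put $J:=\int_0^{t_1}\dd\sigma/z$. Since $z(\sigma)\geq\sigma$ on $(0,1)$, \eqref{Vbound} gives $\bar V\lesssim1+J+\ln\bar V$, and so $\bar V\lesssim1+J$. If $J\leq1$, then $\bar V\lesssim1$ and $J\geq t_1\gtrsim1$. Thus $J\gtrsim1$ in all cases, independently of $\epsilon$ and $\Lambda$.

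Where $1+R\geq W/4$, the first bound in \eqref{Alower} gives $A\gtrsim1$. Elsewhere the second gives $A\geq c_1WJ/(4\pi)$. So $A\gtrsim c_1$ on $(0,\infty)$. If $\epsilon$ was chosen small in terms of $\theta_b$ and $c_1$, then $\arg P\leq\pi-\epsilon$ by Lemma \ref{P}(ii). Hence $\alpha=\arg P$.

\emph{Step 3: the fixed point is a steady pair.} By \eqref{g} and \eqref{nondeg}, $z'(\rho)I(\rho)$ is bounded for $\rho\leq1$, and $g$ is integrable on $\R$. The function $\sigma R'$ is bounded as well. So $P$ is bounded by \eqref{Pbound}. By local regularity, $P$ and $\alpha$ are uniformly H\"older continuous in $\ln\sigma$. Then $R=\tilde R\in C^{1,1/2}_{\rm loc}$, and so $P\in C^{1,1/2}_{\rm loc}(\HH^*)$. Moreover $Y$ extends continuously to $\HH^*$, with $|Y(\zeta)|$ bounded by a multiple of $h(|\zeta|)$, and with $\arg Y=-\alpha$ on $(0,\infty)$.

Consider $(YP/(\zeta z')-B)/\sqrt\zeta$. It is real on the positive axis, since $\alpha=\arg P$. It is real on the negative axis, since $\Re(YPe^{-i\theta})=h=\Re(ke^{-i\theta})$ there. By reflection it is holomorphic on $\C\setminus\{0\}$, and it is bounded by a multiple of $|\zeta|^{-1/2}$. So it vanishes, that is, $k=YP$. We have obtained a truncated wave.

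\emph{Step 4: the speed and the slope.} If $V>V_0$, then $c=\tilde c$ forces $c=c_1$. If $V<V_0$, it forces $c=c_2$. Both contradict Proposition \ref{bounds}, so $V=V_0$.

Finally let $F:=z-c\zeta-e^{i\theta_*}Y/\sin\theta_*$. This function is continuous on $\overline\HH$, and it is $o(|\zeta|)$ at infinity because $\alpha\leq\pi-\epsilon$. Its imaginary part vanishes on the negative axis, and it equals $|Y|\sin(\alpha-\theta_*)/\sin\theta_*\geq0$ on the positive axis. By the Phragm\'en--Lindel\"of principle $\Im F\geq0$ on $\HH$. So $F$ is nondecreasing along the negative axis. Since $F(-\tau)=\Re z(-\tau)+c\tau-h(\tau)\cot\theta_*$, this is \eqref{slope}.
\end{proof}

\subsection{Construction of the travelling wave}\label{limit}

Fix $V>0$. We take the waves of Proposition \ref{fixed} with $V_0=V$ and let $L\to\infty$. By Proposition \ref{max} we have $|P|\leq2V+C$ and $|R'|\leq2Vz'$. Local regularity and \eqref{truncated} bound $P$ in $C^{1,1/2}_{\rm loc}(\HH^*)$. Along a sequence, therefore, the shapes converge, $P$ converges in $C^1_{\rm loc}(\HH^*)$, and $R$ converges locally uniformly on $[0,\infty)$.

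The limit is a steady pair. It satisfies \eqref{N}, by Proposition \ref{bounds}(ii) and Fatou's lemma, so that $m>0$. It also satisfies
\begin{equation}\label{wave}
\begin{gathered}
R'=-(V-u_1)z',\qquad R(0+)=\cos\theta_b,\qquad R\geq-1,\qquad\alpha=\arg P,\\
\cM\leq V^2,\qquad|P|\leq2V+C,\qquad c\geq c_1,\qquad d(\rho)\leq C_0\rho^{-\kappa}\quad(\rho\geq1).
\end{gathered}
\end{equation}
This is the wave of Theorem \ref{main}. Lemma \ref{P} applies to it, and \eqref{friction} holds for all $\rho>0$. By Lemma \ref{flow} it solves the first three lines of \eqref{system}. It is smooth up to the substrate, by repeated use of local regularity and the first equation of \eqref{wave}. The bound \eqref{slope} passes to the limit and gives $\theta>\theta_*$.

\begin{proposition}[The far field]\label{far}
The wave satisfies Theorem \ref{main}(iii), and Theorem \ref{main}(ii) away from the contact point. Moreover $\mb u\to V\mb e_1$ at infinity.
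\end{proposition}
\begin{proof}
Since $A$ is bounded and $z'\geq c_1$, \eqref{average} shows that $I$ is bounded. Hence $\int_1^\infty(1+R)\dd\sigma/\sigma<\infty$, and $R\to-1$. This is the formula for the drag. The formula for the dissipation then follows from \eqref{energy} with $\chi=\chi_n$. At a boundary point with $|\mb u|=V$, the nonconstant subharmonic function $\cM$ would attain its maximum with $\partial_{\mb n}\cM\leq0$, by \eqref{neumann}. This contradicts Hopf's lemma.

Let $P_\infty:=-1+2iV$, whose argument is $\pi\beta$. We have $A-2V=k_z-2(V-u_1)$, and $|k_z|$ is bounded by a multiple of $\sigma^{-\kappa/2}$ for $\sigma\geq1$. So $|P-P_\infty|$, and with it $|\alpha-\pi\beta|$, is integrable on $(1,\infty)$ against $\dd\sigma/\sigma$. By dominated convergence,
\[
\ln\frac{h(\tau)}{m\tau^\beta}=\frac1\pi\int_0^\infty\frac{(\alpha(\sigma)-\pi\beta)(\tau-1)}{(\sigma+1)(\sigma+\tau)}\dd\sigma
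\]
has a finite limit as $\tau\to\infty$. Since $d\to0$, \eqref{subtracted} and rescaling give $z(-\tau)/z(\tau)\to-1$. Also $z(\tau)/\tau\to c>0$. This proves (iii).

As a function of $x$, $R$ is Lipschitz, and $P$ is bounded. So $A$ is uniformly continuous for large $x$, by the Plemelj--Privalov estimate on unit half-discs of $\Omega$. Since $V-u_1\geq0$ is integrable and $k_z\to0$, we get $P\to P_\infty$ along the substrate. By the two-constants theorem and local regularity, $P(\rho\,\cdot)\to P_\infty$ in $C^1_{\rm loc}(\HH^*\setminus(0,\infty))$ as $\rho\to\infty$. Thus the bounded function $P$ has the limit $P_\infty$ along both half-axes, and hence uniformly. By Cauchy's estimate $yP_z\to0$, and \eqref{u} gives $\mb u\to V\mb e_1$.
\end{proof}

\subsection{The contact point}

So far the contact angle has entered only through $R(0+)=\cos\theta_b$. A blow-up argument shows that it is attained.

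\begin{lemma}[Blow-up]\label{blowup}
Consider a sequence of steady pairs with $m_n>0$. Suppose that the $P_n$ are bounded on $\{|\zeta|\leq N_n\}$, uniformly in $n$, for some $N_n\to\infty$. Suppose also that $R_n\to\cos\theta_b$ in $C^1_{\rm loc}(0,\infty)$. Then $\theta_n(1)\to\theta_b$, and $\mb u_n\to\mb 0$ uniformly on $\{|\zeta|=1\}$.
\end{lemma}
\begin{proof}
By Lemma \ref{shapes} and local regularity, every subsequence has a further subsequence along which the shapes converge and $P_n\to P$ locally uniformly on $\HH^*$. The convergence is smooth away from the positive axis. The limit is a steady pair with $R\equiv\cos\theta_b$.

Suppose that $m=0$. Then $\theta\equiv\pi$, so the bounded harmonic function $\Re P$ equals $\cos\theta_b-W\eta/\pi$. This makes $\Im P$ unbounded. So $m>0$.

Now \eqref{energy} with $\chi=\chi_n$ gives $\cS(\mb u)=0$. A rigid motion that is tangent to both parts of the boundary vanishes, so $\mb u=\mb 0$. By \eqref{u} the real part of $P_z$ vanishes, so $P$ is affine in $z$. Being bounded, it is constant. By \eqref{traces} we have $P=e^{i\theta}$, and hence $\theta\equiv\theta_b$. Finally $y\partial_zP_n\to0$ uniformly on $\{|\zeta|=1\}$ by Cauchy's estimate, so $\mb u_n\to\mb u=\mb 0$ there by \eqref{u}.
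\end{proof}

The wave satisfies $|R-\cos\theta_b|+|\sigma R'|\leq4Vz(\sigma)$. So Lemma \ref{blowup} applies to its rescalings by any sequence $\rho_n\to0$. It shows that $\theta\to\theta_b$ and $\mb u\to\mb 0$ at the contact point. This completes the proof of existence and of Theorem \ref{main}(i)--(iii).

\section{Asymptotics in the speed}\label{asymptotics}

In this section we consider the waves of Section \ref{limit}. We recall that implicit constants do not depend on $V$.

\subsection{Fast waves}

\begin{proof}[Proof of Theorem \ref{main}(iv)]
Steps 1--3 assume that $V\geq V_1$, where $V_1=V_1(\theta_b)$ is large.

\emph{Step 1: the drag near the tip.} Let $\rho\leq1/2$. By \eqref{g} we have $I(1)-I(\rho)\lesssim\ln(1/\rho)$. Since $z'$ decreases and $z'(1/2)\leq2$, \eqref{average} gives
\[
\av A_\rho\geq z'(\tfrac12)\av{A/z'}_\rho\geq z'(\tfrac12)\av{A/z'}_1-C\ln\frac1\rho\geq\av A_1-C\ln\frac1\rho .
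\]
We have $A=2u_1+O(1)$, so $\av A_1=2V+O(1)$ by \eqref{friction}. Using \eqref{friction} also for $\rho\geq1/2$, we obtain
\begin{equation}\label{slip}
\av{V-u_1}_\rho\lesssim1+\ln_+(1/\rho)\qquad\text{for all }\rho>0 .
\end{equation}
Since $V-u_1\geq0$, it follows for $\sigma\leq1$ that
\begin{equation}\label{Rnear}
0\leq\cos\theta_b-R(\sigma)\lesssim\int_0^{2\sigma}z(\rho)\av{V-u_1}_\rho\frac{\dd\rho}\rho\lesssim\sigma^{a/2}.
\end{equation}

\emph{Step 2: the tip.} By \eqref{Rnear} and \eqref{Alower}, $A\gtrsim1$ on an interval $(0,t_1]$ that does not depend on $V$. For $\rho\geq t_1$, \eqref{slip} and Chebyshev's inequality give $\av{\mb 1_{\{A\geq1\}}}_\rho\geq1/2$ if $V_1$ is large. So $\av{\arctan A}_\rho\gtrsim1$ for all $\rho>0$. By \eqref{ode}, the implication \eqref{trap} then holds for all $\rho>0$, with $\epsilon_0$ and $\kappa$ depending only on $\theta_b$.

Let $\sigma_0:=\inf\{\rho:d(\rho)\leq\epsilon_0\}$. It is finite since $d\to0$ at infinity. It is positive, since otherwise \eqref{trap} would give $d\equiv0$. We have
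\begin{equation}\label{tip}
d>\epsilon_0\quad\text{on }(0,\sigma_0),\qquad\quad d(\rho)\leq\epsilon_0(\sigma_0/\rho)^\kappa\quad\text{for }\rho\geq\sigma_0 .
\end{equation}
By Lemma \ref{shapes}(i), the derivative of $\ln(\rho/z(\rho))$ with respect to $\ln\rho$ is $\asymp d(\rho)$. On $(0,\sigma_0)$ it is therefore $\gtrsim1$, and \eqref{g} gives
\begin{equation}\label{inner}
z'(\rho)I(\rho)\lesssim1\qquad\text{for }\rho\leq\sigma_0 .
\end{equation}

\emph{Step 3: the size of the tip.} By \eqref{average} we have $I(1)\gtrsim V$. So \eqref{inner} forces $\sigma_0<1$ if $V_1$ is large. Now \eqref{tip} and $z(1)=1$ give $z(\rho)\asymp\rho$ for $\rho\geq\sigma_0$, and $z'(\rho)=1+O((\sigma_0/\rho)^\kappa)$ on $[\sigma_0,1]$. Together with \eqref{g}, \eqref{Rnear} and \eqref{inner}, this yields
\[
\pi I(1)=\int_{\sigma_0}^1(1+R)\frac{\dd\sigma}\sigma+O(1)=W\ln\frac1{\sigma_0}+O(1).
\]
In particular $\ln(1/\sigma_0)\gtrsim V$, so that $V\sigma_0^\kappa\lesssim1$. On the other hand, \eqref{average} gives
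\[
I(1)=\av A_1\big(1+O(\sigma_0^\kappa)\big)+O(1)=2V+O(1).
\]
Hence $z(\sigma_0)\asymp\sigma_0\asymp\ell$. Moreover $|\sigma R'|\leq2Vz(\sigma)$ and $V\ell\lesssim1$. So \eqref{Pbound} and \eqref{inner} give $|P|\lesssim1$ on $\{|\zeta|\leq\sigma_0\}$.

\emph{Step 4: conclusion.} For $1\leq V\leq V_1$ we put $\sigma_0:=1$. By Proposition \ref{bounds}(i) with $V_0=1$ and by \eqref{wave}, the following then hold for all $V\geq1$, with some $\kappa=\kappa(\theta_b)>0$:
\[
\sigma_0\asymp\ell,\qquad z(\rho)\asymp\rho\ \text{ and }\ d(\rho)\lesssim(\sigma_0/\rho)^\kappa\ \text{ for }\rho\geq\sigma_0,\qquad|P|\lesssim1\ \text{ for }|\zeta|\leq\sigma_0 .
\]
At the point $z(-\tau)$ we have $r\asymp z(\tau)$ and $\pi-\theta\asymp d(\tau)$. This gives the first claim for $\tau\geq\sigma_0$. For $\tau\leq\sigma_0$ it is trivial, since then $r\lesssim\ell$.

For the second claim, take any sequence of waves with $V_n\geq1$ and of points $z_n(-\tau_n)$ with $r_n/\ell_n\to0$. Then $\tau_n/\sigma_{0,n}\to0$ and $V_nz_n(\tau_n)\to0$. So Lemma \ref{blowup} applies to the waves rescaled by $\tau_n$, and it gives $\theta_n(\tau_n)\to\theta_b$.
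\end{proof}

\subsection{Slow waves}

We recall the flow of Moffatt \cite{Moffatt} and of Huh and Scriven \cite{HS} in a wedge of opening $\gamma\in(0,\pi]$. In polar coordinates $(r,\varphi)$ its stream function is
\begin{equation}\label{HS}
r\,\frac{\gamma\cos\gamma\sin(\varphi-\gamma)-(\varphi-\gamma)\sin\gamma\cos(\varphi-\gamma)}{\gamma-\sin\gamma\cos\gamma}.
\end{equation}
The velocity is $\mb e_1$ on $\{\varphi=0\}$. It is tangent and free of shear stress on $\{\varphi=\gamma\}$. The shear rate on the substrate is $-\Phi(\cos\gamma)/x$, where
\[
\Phi(\cos\gamma):=\frac{2\sin^2\gamma}{\gamma-\sin\gamma\cos\gamma}.
\]
The function $\Phi$ is Lipschitz on $[-1,\cos\theta_b]$.

\begin{proof}[Proof of Theorem \ref{main}(v)]
Let $V\leq1$.

\emph{Step 1: bounds at each scale.} Put $E_j:=\int_{\Omega_{2^j}}|\nabla\mb u|^2$ and $f_j:=R(2^{j-1})-R(2^j)\geq0$. Let $\phi$ be smooth with compact support in $\HH^*$, and let it vanish on $\R$. Testing \eqref{system} with $(\partial_y\phi,-\partial_x\phi)$ gives
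\begin{equation}\label{weak}
2\int_\Omega\cS(\mb u):\cS(\partial_y\phi,-\partial_x\phi)=-\int_0^\infty\partial_y\phi\,R'\dd\sigma .
\end{equation}
We take $\phi=z(2^j)\phi_0(2^{-j}\zeta)$. Here $\phi_0$ is fixed and supported in $\{1/4<|\zeta|<2\}$, with $\partial_\eta\phi_0\geq\mb 1_{[1/2,1]}$ on the positive axis. This gives $f_j^2\lesssim E_{j-1}+E_j+E_{j+1}$.

On the substrate $|\mb u|\leq V$ and $\psi=0$. By Poincar\'e's inequality, the integral of $|\cM|\dd\xi\dd\eta$ over the $j$th half-annulus is therefore $\lesssim V^2+E_j$. We use \eqref{energy} with $\chi=1/\cosh(\epsilon(\xi-\xi_0))$, which is admissible by approximation and satisfies $|\chi''|\leq\epsilon^2\chi$. With $w_j:=\chi(j\ln2)$, Lemma \ref{korn} gives
\begin{equation}\label{weighted}
\sum_jw_jE_j\lesssim\sum_jw_j\big(\epsilon^2(V^2+E_j)+VE_j^{1/2}\big).
\end{equation}
The sums are finite. We fix a small $\epsilon$ and absorb. Since $\xi_0$ is arbitrary, we find $E_j\lesssim V^2$ and $f_j\lesssim V$ for all $j\in\mathbb Z$.

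\emph{Step 2: the surface is locally a wedge.} Take waves with $V_n\to0$, and rescale them by arbitrary $\rho_n$. Along a subsequence the shapes converge, and $R_n$ converges locally uniformly to a constant $\cos\gamma$ with $\gamma\in[\theta_b,\pi]$, by Step 1. Moreover $P_n\to P$ smoothly on compact subsets of $\HH^*\setminus(0,\infty)$.

The limit $P$ is bounded, and $\Re P_z=0$ by \eqref{u} and Step 1. So $P$ is constant, and $\Re P=\cos\gamma$ by Poisson's formula. Since $|q_n|\leq V_n$, \eqref{traces} gives $P=e^{i\theta}$. Thus the limiting domain is the wedge of opening $\gamma$. As the $\rho_n$ were arbitrary,
\begin{equation}\label{Rcos}
\sup_{\rho>0}|R(\rho)-\cos\theta(\rho)|\to0\qquad\text{as }V\to0 .
\end{equation}

\emph{Step 3: the drag at one scale.} Suppose in addition that $z_n(\rho_n)\to\infty$. By Step 1, a subsequence of $\mb u_n/V_n$ converges weakly in $H^1$ on every half-annulus to a field $\mb v$. This field is divergence-free in the wedge and tangent to its sides, and its Dirichlet integrals over the sets $\Omega_{2^j}$ are bounded. It equals $\mb e_1$ on the substrate, because $f_j\lesssim V$ implies $\av{V-u_1}_\rho\lesssim V/z(\rho)$. By \eqref{weak}, for $\phi$ with $\partial_y\phi=0$ on the substrate, $\mb v$ is a Stokes flow without shear stress on the free side.

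Subtract the flow \eqref{HS} from $\mb v$. The stream function of the difference is biharmonic. It vanishes together with its gradient on one side and together with its Laplacian on the other, so it is smooth up to both sides. Hence \eqref{energy} holds for the difference without the last term, and \eqref{weighted} holds with $V=0$. So the difference vanishes.

We now pass to the limit in \eqref{weak} for general $\phi$. The locally bounded measures $-\mathrm dR_n/V_n$ converge weakly to $\Phi(\cos\gamma)\dd x/x$. From here on we regard $R$ as a function of $x=z(\sigma)$. We have shown that
\begin{equation}\label{euler}
R(ex)=R(x)-V\Phi(R(x))+o(V)\qquad\text{as }V\to0,\text{ uniformly in }x\geq V^{-1/2}.
\end{equation}

\emph{Step 4: integration.} For $x\leq V^{-1/2}$ we have $|R-\cos\theta_b|\leq2V^{1/2}$. So \eqref{euler} is a consistent Euler scheme, with step $V$ in the variable $s=V\ln x$, for the equation $\mathrm dR/\mathrm ds=-\Phi(R)$ with the initial value $\cos\theta_b$. The solution of this equation is $\cos\Theta(s)$, where $\Theta(s):=G^{-1}(G(\theta_b)+s)$.

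By Gronwall's inequality, $R(x)-\cos\Theta(V\ln(1+x))\to0$ uniformly on every set on which $V\ln(1+x)$ is bounded. Both terms are nonincreasing and at least $-1$, and $\cos\Theta(s)\to-1$ as $s\to\infty$. So the convergence is uniform in $x>0$. Finally $r\asymp z(\tau)$ at the point $z(-\tau)$, and $\Theta$ is uniformly continuous. The claim now follows from \eqref{Rcos}.
\end{proof}

\end{document}
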